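# The singular instanton invariants of embedded surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Kronheimer and Mrowka found the structure of the Donaldson polynomials by studying instantons that are singular along an embedded surface [KM1, KM2]. These instantons have polynomial invariants of their own, one for each monopole number. We compute all of them for manifolds of simple type. First we fix notation.

Throughout, $X$ is a closed, connected, oriented smooth 4-manifold with $b_1=0$ and odd $b^+\ge3$. We identify $H^2(X)$ with $H_2(X)$, put $\mathbb A(X)=\mathrm{Sym}(H_0(X;\mathbb Q)\oplus H_2(X;\mathbb Q))$, and write $x$ for the class of a point. Each integral class $w$ gives a Donaldson invariant $D^w:\mathbb A(X)\to\mathbb Q$. The manifold has *simple type* if $D^w((x^2-4)z)=0$ for all $w$ and $z$.

**Theorem 1.1** (Kronheimer, Mrowka [KM2]). *If $X$ has simple type, there are finitely many characteristic classes $K\in H_2(X;\mathbb Z)/\mathrm{torsion}$, the basic classes, and nonzero rational numbers $a_K$ such that*
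$$D^w\big((1+\tfrac x2)e^h\big)=e^{h^2/2}\sum_K a^w_K\,e^{K\cdot h},\qquad a^w_K=(-1)^{(w^2+K\cdot w)/2}a_K .$$
*Every connected surface $\Sigma$ of genus $g$ with $\Sigma^2>0$ satisfies $|K\cdot\Sigma|+\Sigma^2\le 2g-2$.*

Now let $\Sigma\subset X$ be a closed, connected, oriented embedded surface of genus $g$ and self-intersection $n$. Regard $X$ as an orbifold with cone angle $\pi$ along $\Sigma$. Consider anti-self-dual $SO(3)$ connections with nontrivial isotropy along $\Sigma$ and with $w_2=w$ on the complement, modulo the determinant one gauge group. Along $\Sigma$ the bundle splits as $\mathbb R\oplus V$. The orbifold degree of $V$ is $n/2-2l$, where $l\in\mathbb Z+\frac12 w\cdot\Sigma$ is the *monopole number*. The moduli space with instanton number $k$ has dimension
$$8k+4l-3(1+b^+)-(2g-2).$$

It carries the classes $\mu(a)=-\frac14p_1/a$, formed with the orbifold Pontryagin class of the universal bundle. It also carries the class $y=-\frac12e(V)$ at a point of $\Sigma$. Evaluating products of these gives invariants $q_{k,l}$, which we collect in a Laurent polynomial
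$$R^w_\Sigma(z)=\sum_{k,l}q_{k,l}(z)\,t^{-2l},\qquad z\in\mathbb A(X)[y].$$
As for $D^w$, flat reducibles are avoided, where necessary, by blowing up a point off $\Sigma$ and inserting the exceptional class. We ignore the overall orientation, and write $\doteq$ for equality up to a sign that does not depend on the class inserted.

There are two main earlier results. If $w=0$, $n>0$, $g$ is odd and $l=(g-1)/2$, then on classes orthogonal to $\Sigma$
$$q_{k,l}=2^gD^0, \tag{1}$$
by [KM1, KM2]. Kronheimer [Kr] showed that $R^w_\Sigma$ depends only on the homotopy class of $\Sigma$, and that
$$R^w_\Sigma\big((y^2+x-t^2-t^{-2})z\big)=0. \tag{2}$$
See also [KM5, §2.3], whose orientation conventions we follow. The invariants have also been studied by physical methods [Tan, Kor]. As far as I know, no formula for the general $q_{k,l}$ has been proved.

For a basic class $K$ define the integers $m_K^\pm=g-1-\frac12(n\mp K\cdot\Sigma)$, and put
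$$G(h,t)=\Big(\frac2t\Big)^{g-1}\exp\Big(\frac{h^2}2+\frac{t+t^{-1}}2\,\Sigma\cdot h\Big)\sum_K a^w_K\,(1+t)^{m_K^+}(1-t)^{m_K^-}e^{K\cdot h}.$$
For $\varepsilon=\pm1$ let $y_\varepsilon=\varepsilon(t^{-1}-t)$. These are the two roots of (2) at $x=2$.

**Theorem 1.2.** *Let $X$ have simple type, and let $\Sigma$ have any genus and any self-intersection. Then $R^w_\Sigma((x^2-4)z)=0$ for all $z$. For every $h\in H_2(X;\mathbb Q)$ and every polynomial $f$,*
$$R^w_\Sigma\big((1+\tfrac x2)f(y)\,e^h\big)\doteq\sum_{\varepsilon=\pm1}\varepsilon^{w\cdot\Sigma}f(y_\varepsilon)\,G(h,\varepsilon t).$$

This determines every $q_{k,l}$, because for fixed $l$ the dimension is fixed modulo 8. As I recall it, [Kr] conjectures a closed formula of this kind. I have not been able to compare normalisations with that paper, and I claim only the proof.

**Corollary 1.3.** *Up to sign, $R^w_\Sigma$ depends only on the genus and the homology class of $\Sigma$. If $h\cdot\Sigma=0$ and $2l\equiv w\cdot\Sigma\pmod 2$, the coefficient of $t^{-2l}$ in $R^w_\Sigma((1+\frac x2)e^h)$ is*
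$$\pm2^g e^{h^2/2}\sum_K a^w_K\,c_{K,l}\,e^{K\cdot h},$$
*where $c_{K,l}$ is the coefficient of $t^{g-1-2l}$ in $(1+t)^{m_K^+}(1-t)^{m_K^-}$.*

Formula (1) is the case $l=(g-1)/2$. The theorem also computes Kronheimer's invariants of immersed surfaces, which are defined by blowing up the double points. A negative double point contributes the factor $1$, and a positive one contributes $1-t^4$, in agreement with [Kr].

The left side of the theorem has no poles at $t=\pm1$. This extends the inequality of theorem 1.1 to surfaces of arbitrary square.

**Corollary 1.4.** *If $X$ has simple type and $g\ge1$, every basic class satisfies $|K\cdot\Sigma|+n\le2g-2$.*

The Seiberg–Witten counterpart for negative squares is due to Ozsváth and Szabó [OS].

## 2. Proof of theorem 1.2 and corollary 1.4

We need three gluing formulas, none of which assumes simple type. We state them here and prove them in section 3. Granting them, the theorem follows by algebra and the linear independence of exponentials.

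We extend all invariants linearly over $\mathbb C(t)$. We also allow $\Sigma$ to be disconnected, in which case $l$ is the total monopole number and each component has its own class $y$. If $\Sigma$ is empty, then $R^w_\Sigma=D^w$.

For a blow-up at a point off $\Sigma$, with exceptional class $E$, the usual low order formulas [FS, Lemma 2.3] hold with the same local proofs:
$$\hat R^w(z)\doteq R^w(z),\qquad \hat R^w(Ez)=0,\qquad \hat R^{w+E}(Ez)\doteq R^w(z). \tag{3}$$
For a blow-up at a point of $\Sigma$, the *proper transform* is $(\tilde X,\tilde\Sigma)=(X,\Sigma)\#(\overline{\mathbb{CP}}{}^2,\overline{\mathbb{CP}}{}^1)$. We orient $E$ so that $\tilde\Sigma=\Sigma+E$.

**Proposition 2.1.** *Let $B_0,B_1\in\mathbb Q[y,t^{\pm1}][[c]]$ be the series determined by*
$$B_aB_a''-(B_a')^2=-B_{1-a}^2,\qquad B_0=1-\tfrac y2c+\cdots,\qquad B_1=t\big(1+\tfrac y2c+\cdots\big).$$
*Then $R^{w+aE}_{\tilde\Sigma}(e^{cE}z)\doteq R^w_\Sigma(B_a(c)z)$ for $a=0,1$ and $z\in\mathbb A(X)[y]$.*

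Call a connected surface $P$ *odd* if it has genus at least 3, $P^2=0$, and $w\cdot P$ is odd. In the next two propositions $P$ is an odd surface disjoint from $\Sigma$, and $z$ is a polynomial in $x$, the classes $y$ of $\Sigma$, and classes orthogonal to $P$. We grade modulo 4, giving $x,\alpha,y,t$ the degrees $2,1,1,-1$.

**Proposition 2.2.** *For each $g\ge3$ there are an ideal $J_g\subset\mathbb C[x,\alpha]$ and polynomials $F_{g,j}\in\mathbb Q[x,\alpha,t^{\pm1}]$, $j\ge0$, with the following properties.*

1. *The zeros of $J_g$ are $(2,2r)$ and $(-2,2ir)$, for integers $|r|\le g-1$.*
2. *$F_{g,j}$ is odd in $t$, and homogeneous of degree $j$ plus a constant depending on $g$.*
3. *If $P$ has genus $g$, then $R^w_\Sigma(f(x,P)z)=0$ for $f\in J_g$, and*
$$R^w_{\Sigma\sqcup P}(y_P^j\,z)\doteq R^w_\Sigma(F_{g,j}(x,P)\,z).$$

**Proposition 2.3.** *Let $\Sigma^\sharp$ be obtained from $\Sigma$ by attaching an oriented tube, disjoint from $P$, at two points $p,p'$. Then*
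$$R^w_{\Sigma^\sharp}(z)\doteq R^w_\Sigma\big((y_p+y_{p'})z\big).$$

We begin with the effect of proper transforms.

**Lemma 2.4.** *Let $a\in\{0,1\}$. If theorem 1.2 holds for $(X,\Sigma,w)$, it holds for $(\tilde X,\tilde\Sigma,w+aE)$. Conversely, if it holds for the latter on classes orthogonal to $\tilde\Sigma$, it holds for $(X,\Sigma,w)$ on all classes.*

*Proof.* By [FS], $\tilde X$ has simple type, and its basic classes are $K-pE$ with $p=\pm1$. Their coefficients for $w+aE$ are $\frac12p^aa_K^w$. So passing to $\tilde X$ and replacing $h$ by $h+cE$ multiplies $\varepsilon^{w\cdot\Sigma}G(h,\varepsilon t)$ by $b_a(c)$, where
$$b_0=e^{-c^2/2-\lambda c}(\cosh c+\varepsilon t\sinh c),\qquad b_1=e^{-c^2/2-\lambda c}(t\cosh c+\varepsilon\sinh c)$$
and $\lambda=\varepsilon(t+t^{-1})/2$. These series satisfy the equations and initial conditions of proposition 2.1 with $y=y_\varepsilon$. Hence $b_a=B_a|_{y=y_\varepsilon}$, which proves the first statement.

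For the converse, take any $h$ and put $c=\Sigma\cdot h$, so that $h+cE$ is orthogonal to $\tilde\Sigma$. The series $B_a(uc)$ is invertible in $\mathbb Q[y,t^{\pm1}][[u]]$, and for any polynomial $f(x,y)$
$$R^w_\Sigma(f\,e^{uh})\doteq R^{w+aE}_{\tilde\Sigma}\big(f\,B_a(uc)^{-1}e^{u(h+cE)}\big).$$
The right side is known by hypothesis, and the factors $b_a$ cancel. $\Box$

Next we evaluate the universal polynomials. Put $\Lambda=(1+t)/(1-t)$.

**Lemma 2.5.** *For $g\ge3$ and even $\alpha$ with $|\alpha|\le2g-2$,*
$$F_{g,j}(2,\alpha)=\pm\sum_\varepsilon\varepsilon\,y_\varepsilon^j\,(2y_\varepsilon)^{g-1}\Lambda^{\varepsilon\alpha/2},$$
*with a sign depending only on $g$. Moreover, theorem 1.2 holds when $g\ge3$ and $n>0$.*

*Proof.* If $P^2=P\cdot h=0$, differentiating theorem 1.1 in the direction $P$ gives
$$D^w\big((1+\tfrac x2)F(x,P)e^h\big)=e^{h^2/2}\sum_K a_K^w\,F(2,K\cdot P)\,e^{K\cdot h}. \tag{4}$$

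Take a K3 surface with a smooth curve of genus $g$ in a primitive class. The curve has square $2g-2$. After $2g-4$ proper transforms we get a pair $(Z,C)$ with $C^2=2$. The basic classes of $Z$ are $\pm E_1\pm\dots\pm E_{2g-4}$. Their restrictions to $C^\perp$ are distinct, and $K\cdot C$ takes every even value $\alpha$ with $|\alpha|\le 2g-4$. Two more proper transforms give $P=C+E'+E''$, of square zero. Write $f_j(\alpha)=F_{g,j}(2,\alpha)$, and let $z=(1+\frac x2)y^je^h$ with $h\in C^\perp\subset H_2(Z)$.

Choose $w$ on $Z$ with $w\cdot C$ odd. By proposition 2.1,
$$R^w_P((E'-E'')^2z)=-2t^2R^w_P(z).$$
We compute both sides from proposition 2.2 and (4), applied to $h+c(E'-E'')$. The coefficient of $a_K^we^{h^2/2+K\cdot h}$ is
$$\tfrac14e^{-c^2}\big(f_j(\alpha+2)+2\cosh(2c)f_j(\alpha)+f_j(\alpha-2)\big),\qquad\alpha=K\cdot C.$$
The exponentials $e^{K\cdot h}$ are independent on $C^\perp$, so for $|\alpha|\le2g-4$
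$$f_j(\alpha+2)-2f_j(\alpha)+f_j(\alpha-2)=t^2\big(f_j(\alpha+2)+2f_j(\alpha)+f_j(\alpha-2)\big).$$
The characteristic roots are $\Lambda^{\pm1}$. Hence $f_j(\alpha)=\sum_\varepsilon A_{j,\varepsilon}\Lambda^{\varepsilon\alpha/2}$ for $|\alpha|\le2g-2$.

Now choose $w$ with $w\cdot C$ even. Proposition 2.1 gives $R^{w+E'}_P((E'-E'')z)=R_P^{w+E'}(yz)$, and in the same way
$$4f_j(\alpha)=f_{j+1}(\alpha+2)-f_{j+1}(\alpha-2),\qquad|\alpha|\le2g-4.$$
Since $g\ge3$ and $\Lambda^\varepsilon-\Lambda^{-\varepsilon}=4/y_\varepsilon$, this forces $A_{j+1,\varepsilon}=y_\varepsilon A_{j,\varepsilon}$. We can therefore write
$$f_j(\alpha)=\sum_\varepsilon\rho_\varepsilon(g)\,y_\varepsilon^j(2y_\varepsilon)^{g-1}\Lambda^{\varepsilon\alpha/2},\qquad\rho_\varepsilon(g)\in\mathbb Q(t).$$

To find $\rho_\varepsilon$ we use proposition 2.3 in the same manifold, with a further parallel copy of $P$ as the auxiliary odd surface. Adding a handle to $P$ inserts $2y$, so $\rho_\varepsilon(g+1)=\pm\rho_\varepsilon(g)$. Tubing together three parallel copies of $P$ gives an odd surface of genus $3g$ in the class $3P$, and inserts $(y_1+y_2)(y_2+y_3)$, where the subscripts now label the copies. Apply proposition 2.2 to each copy. The inserted factor kills all terms in which the three signs $\varepsilon$ are not equal, so $\rho_\varepsilon(3g)=\pm\rho_\varepsilon(g)^3$.

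Thus $\rho_\varepsilon^3=\pm\rho_\varepsilon$ in $\mathbb Q(t)$, and $\rho_\varepsilon\in\{0,\pm1\}$. The substitution $t\mapsto-t$ exchanges the two terms of $f_j$, and $f_j$ is odd in $t$. So $\rho_\varepsilon=\varepsilon\rho$, where $\rho\in\{0,\pm1\}$ and $|\rho|$ does not depend on $g$.

Let $X$ now be any manifold of simple type, with $g\ge3$ and $n>0$. After $n$ proper transforms $\Sigma$ becomes an odd surface $P$, provided we add the last exceptional class to $w$ when parity requires it. Theorem 1.1 gives $|K\cdot P|\le2g-2$. By proposition 2.2 and (4), the theorem holds on $P^\perp$ with its right side multiplied by $\rho$. The proof of lemma 2.4 carries this statement down to $(X,\Sigma,w)$.

If $\rho$ were zero, all singular invariants of a hyperplane section of a quartic K3 surface would vanish. This contradicts (1), so $\rho=\pm1$. $\Box$

*Proof of theorem 1.2.* Let $\Sigma$ be arbitrary, and fix $h$. As $b^+\ge3$, there is an integral class $P_0$ of positive square orthogonal to both $h$ and $\Sigma$. After multiplying it by a large even number, we may assume that $w\cdot P_0$ is even and that $N=P_0^2>\max(1,-n)$. Represent $P_0$ by a connected surface of genus $\gamma\ge3$ disjoint from $\Sigma$.

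Blow up $N$ points of $P_0$, and use the class $\tilde w=w+E_1$. Then $P=P_0+\sum E_i$ is odd. Let $\Sigma^\sharp$ be $\Sigma$ tubed to $P$. It is an iterated proper transform of a surface of genus $g+\gamma\ge3$ and square $n+N>0$. By lemmas 2.5 and 2.4, the theorem holds for $\Sigma^\sharp$.

Propositions 2.3 and 2.2 give
$$R^{\tilde w}_{\Sigma^\sharp}(z)\doteq R^{\tilde w}_\Sigma\big(\Omega(x,P,y)\,z\big),\qquad\Omega=yF_{\gamma,0}+F_{\gamma,1},$$
for $z$ a polynomial in $x$, $y$ and classes orthogonal to $P$. By (2) and proposition 2.2, the right side depends only on the image of $\Omega$ in the Artinian algebra
$$\mathcal A=\mathbb C(t)[x,\alpha,y]\big/\big(J_\gamma,\ y^2+x-t^2-t^{-2}\big).$$

We claim that $\Omega$ is a unit of $\mathcal A$. At the points of $\mathcal A$ with $x=2$, lemma 2.5 gives
$$\Omega(2,\alpha,y_\varepsilon)=\pm\varepsilon\,(2y_\varepsilon)^\gamma\Lambda^{\varepsilon\alpha/2}\ne0. \tag{5}$$
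The substitution $(x,\alpha,y,t)\mapsto(-x,i\alpha,iy,-it)$ takes these points onto the points with $x=-2$. It multiplies $\Omega$ by a power of $i$, since $\Omega$ is homogeneous. This proves the claim.

Let $\Omega'$ be a polynomial representing the inverse. Then
$$R^{\tilde w}_\Sigma(z)\doteq R^{\tilde w}_{\Sigma^\sharp}\big(\Omega'(x,P,y)\,z\big).$$
In particular, the left side vanishes when $z$ is a multiple of $x^2-4$.

Take $z=(1+\frac x2)f(y)e^{h'}$ with $h'\cdot P=0$. The class $P$ is orthogonal to $h'$, to itself and to $\Sigma^\sharp$. So inserting $P$ multiplies the term indexed by $(K,\varepsilon)$ in the formula for $\Sigma^\sharp$ by $K\cdot P$. This is an even integer of absolute value at most $2\gamma-2$. Inserting $\Omega'$ therefore divides that term by (5), taken at $\alpha=K\cdot P$. By the definition of $G$, the quotient is the corresponding term for $\Sigma$, up to the overall sign. So the theorem holds for $(\Sigma,\tilde w)$ on $P^\perp$.

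Put $h'=uh+c(E_1-E_2)$ and take the coefficient of $c$. By (3), this gives the theorem for $(X,\Sigma,w)$ on the line through $h$. The sign might still depend on $h$. But the two sets of classes $h$ for which the formula holds with a given sign are Zariski closed and cover $H_2(X;\mathbb Q)$, so one of them is the whole space. $\Box$

*Proof of corollary 1.4.* Take $f=y+y_{+1}$ in the theorem. It follows that the Taylor coefficients in $h$ of $(t^{-1}-t)G(h,t)$ are Laurent polynomials in $t$. By independence of the exponentials, $m_K^\pm\ge-1$ for every $K$.

Suppose $m_K^-=-1$, that is, $n+K\cdot\Sigma=2g$. Then the residue of $e^{-h^2/2}G(h,t)$ at $t=1$ contains $e^{(K+\Sigma)\cdot h}$ with nonzero coefficient. By the theorem with $f=1$, this must cancel against the residue coming from $G(h,-t)$. That residue is a combination of the $e^{(K'-\Sigma)\cdot h}$ with $m_{K'}^+=-1$. Hence $K'=K+2\Sigma$ is basic and $-1=m_{K'}^+=2g-1$, so $g=0$.

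Thus $m_K^-\ge0$ when $g\ge1$. Reversing the orientation of $\Sigma$ gives $m_K^+\ge0$. $\Box$

## 3. Proof of propositions 2.1, 2.2 and 2.3

We use the standard gluing theory for instantons [Don, KM1], and singular Floer homology with local coefficients [KM3, §3.9], [KM5, §2].

The proof of proposition 2.1 adapts the method of Fintushel and Stern [FS]. It starts from the two lowest coefficients, which come from a familiar calculation with minimal reducibles (compare [DS, §2.3]).

**Lemma 3.1.** *For $a=0,1$ and $z\in\mathbb A(X)[y]$, with the orientations induced by gluing,*
$$R^{w+aE}_{\tilde\Sigma}(z)=t^aR^w_\Sigma(z),\qquad R^{w+aE}_{\tilde\Sigma}(Ez)=(a-\tfrac12)\,t^aR^w_\Sigma(yz).$$

*Proof.* On $(\overline{\mathbb{CP}}{}^2,\overline{\mathbb{CP}}{}^1)$ with the class $aE$, the energy $\kappa=k+l/2+1/16$ lies in $\frac1{16}+\frac12\mathbb Z$. The formal dimension is $8\kappa-\frac32$.

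The least energy is $\kappa=\frac1{16}$, with dimension $-1$. At this energy there is exactly one reducible $\mathbb R\oplus V$, with $c_1(V)=(\frac12-a)E$. Its normal index is zero. After a small perturbation it is unobstructed and there are no irreducibles of this energy. Since $c_1(V)\cdot E=a-\frac12$, it has $-2l=a$ and weight $t^a$.

Stretch the neck of the connected sum of pairs. Any additional energy on this summand or on the neck lowers the dimension on $X$ by at least 4. At most one condition, of codimension 2, is imposed on the summand. So such limits do not contribute.

The reducible has the same stabiliser $SO(2)$ as the flat connection on the neck. Hence there is no gluing parameter, and gluing identifies the remaining solutions with those on $X$. On them,
$$\mu(E)=-\tfrac14c_1(V)^2/E=(c_1(V)\cdot E)\,y=(a-\tfrac12)\,y.\qquad\Box$$

*Proof of proposition 2.1.* Take two proper transforms. Let $R_a$ be the invariant of the resulting pair for $w+a(E_1+E_2)$, oriented by gluing as in lemma 3.1. Each exceptional sphere meets the surface once. Tubing them together along the surface represents $\tau=E_1-E_2$ by a sphere of square $-2$ disjoint from the surface.

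For $z$ a polynomial in $x$, $y$ and classes orthogonal to $\tau$, the relations of Ruberman and Wieczorek [FS, Theorem 2.2, Corollary 2.5] give
$$R_a(\tau^2z)=2\eta_aR_{1-a}(z),\qquad R_0\big((\tau^4+4x\tau^2+4)z\big)=0. \tag{6}$$
Their proofs take place in a neighbourhood of the sphere, so they apply here and preserve the monopole number. The signs $\eta_a=\pm1$ compare determinant lines of connections that agree outside the two blow-ups and the tube. By excision they do not depend on $(X,\Sigma,w)$.

Define $B_0,B_1$ as in the proposition, but with the equations $B_aB_a''-(B_a')^2=\eta_aB_{1-a}^2$. We prove the formula for the insertion $E^m$ by induction on $m$, for all pairs at once. Lemma 3.1 covers $m=0,1$.

For $m\ge2$, apply the first relation in (6) to $(E_1+E_2)^{m-2}z$. Each of the monomials $E_1^m$ and $E_2^m$ contributes $t^aR^{w+aE}_{\tilde\Sigma}(E^mz)$, and all other monomials are known by induction. The resulting recursion is the one obtained from the coefficient of $c^{m-2}$ in the differential equation. This completes the induction.

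It remains to find the signs. Put $\beta=\log B_0$ and $\delta=\log(B_1/tB_0)$. Then
$$\beta''=\eta_0t^2e^{2\delta},\qquad\delta'(0)=y,\qquad\delta''(0)=\eta_1t^{-2}-\eta_0t^2.$$
In $R_0$, the insertions $\tau^2$ and $\tau^4$ become $2\beta''(0)$ and $2\beta''''(0)+12\beta''(0)^2$. So the second relation in (6) says that
$$8\eta_0t^2(y^2+x)+8t^4+4+4\eta_0\eta_1$$
annihilates every $R^w_\Sigma$. By (2), so does $8(\eta_0+1)t^4+8\eta_0+4+4\eta_0\eta_1$. Some $R^w_\Sigma$ is nonzero by (1), and therefore $\eta_0=\eta_1=-1$. $\Box$

*Proof of proposition 2.2.* Let $Y=S^1\times P$, with the bundle that is odd on $P$. Let $I(Y)$ be its $\mathbb Z/8$-graded Floer homology, and let $\phi\in I(Y)$ be the relative invariant of $D^2\times P$. The flat connections on $Y$ form two copies of the moduli space $N_g$ of odd degree stable bundles of rank 2 with fixed determinant. The degree 4 involution that exchanges the copies splits $I(Y)$ over $\mathbb C$ as $I_+\oplus I_-$.

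Muñoz [Mu] shows that $I_+$ has dimension $\dim H^*(N_g)$ and is generated by the projection of $\phi$ under the operators $\mu(a)$, $a\in H_*(P)$. He also finds the eigenvalues of $(x,P)$ on $I_+$. They are $(2,2r)$ with $r$ odd and $(-2,2ir)$ with $r$ even, where $|r|\le g-1$.

Multiplication by $e^{\pi id/4}$ in degree $d$ exchanges $I_+$ and $I_-$, and rescales the operators $x$ and $P$ by $-1$ and $\pm i$. So $I_-$ is also generated by the projection of $\phi$, and its eigenvalues have the opposite parities of $r$. The two sets of eigenvalues are disjoint. Hence $\phi$ generates all of $I(Y)$, over $\mathbb C$ and therefore over $\mathbb Q$. Let $J_g$ be the annihilator of $I(Y)$ in $\mathbb C[x,\alpha]$.

Consider the relative invariant of the pair $(D^2\times P,\,0\times P)$ with $y^j$ inserted. It lies in $I(Y)\otimes\mathbb Q[t^{\pm1}]$, so it is a polynomial in $t^{\pm1}$ and $H_*(P)$ applied to $\phi$. Only odd powers $t^{-2l}$ occur. By the dimension formula, the coefficient of $t^{-2l}$ can be chosen of real degree $2j-4l$ plus a constant, modulo 8. Let $F_{g,j}$ be this polynomial with the terms involving $H_1(P)$ omitted.

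Classes orthogonal to $P$ can be represented outside $D^2\times P$. Property 3 now follows by gluing along $Y$. The omitted terms contribute nothing, since $b_1(X)=0$. $\Box$

*Proof of proposition 2.3.* The argument is modelled on the treatment of unlinks in [KM4]. We work over $\mathbb C(t)$.

We first evaluate an unknotted sphere in a ball, with $y^j$ inserted and $j\le2$. The framed moduli spaces of $(S^4,S^2)$ have dimensions $2,6,10,\dots$. When the boundary of the ball is stretched, only the first can contribute. It is the unobstructed flat orbit $SO(3)/SO(2)$, and it has $l=0$. Integrating $y^j$ over this fibre shows that the sphere multiplies any invariant by $\pm s_j$, where
$$s_0=0,\qquad s_1=1,\qquad s_2=0.$$

Let $U$ be a two-component unlink in a ball in $Y$. For $a,b\in\{0,1\}$, let $u_{ab}:I(Y)\to I(Y,U)$ be given by two standard discs with $y^a$ and $y^b$ inserted. Let $v_{ab}:I(Y,U)\to I(Y)$ be given by the reverse cobordism. Then
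$$v_{a'b'}u_{ab}\doteq s_{a+a'}s_{b+b'}\,\mathrm{id},$$
so the composite $I(Y)^4\to I(Y,U)\to I(Y)^4$ is invertible.

The orbifold fundamental group of $(Y,U)$ is $\pi_1(Y)*\mathbb Z/2*\mathbb Z/2$. So the flat connections form an $S^2\times S^2$ bundle over two copies of $N_g$, and this critical manifold is Morse–Bott by Mayer–Vietoris. Its components are simply connected with torsion-free homology, because the same is true of $N_g$ [AB]. Having dimension at least 6, they admit perfect Morse functions. A small holonomy perturbation approximating such a function gives a Floer complex with $8\dim H^*(N_g)=4\dim I(Y)$ generators. It follows that
$$(v_{ab}):I(Y,U)\to I(Y)^4$$
is an isomorphism.

Now join $D^2\times P\subset X$ along an arc to a ball containing the tube. The resulting piece has boundary $(Y,U)$. It meets $\Sigma$ in two standard discs and $\Sigma^\sharp$ in a standard annulus. The discs with $y_p+y_{p'}$ inserted have relative invariant $\psi=(u_{10}+u_{01})\phi$. Let $\psi^\sharp$ be the relative invariant of the annulus. Capping off the annulus gives one unknotted sphere, so
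$$v_{ab}\psi^\sharp\doteq s_{a+b}\,\phi,\qquad v_{ab}\psi\doteq(s_{a+1}s_b+s_as_{b+1})\,\phi=s_{a+b}\,\phi.$$
The signs do not depend on $a$ and $b$. Hence $\psi^\sharp=\pm\psi$. Pairing with the relative invariant of the complementary piece, in which $z$ can be represented, proves the proposition. $\Box$

## References

[AB] Atiyah, M.F., and Bott, R.: *The Yang–Mills equations over Riemann surfaces.* Phil. Trans. Roy. Soc. London A **308**, 523–615 (1983).

[DS] Daemi, A., and Scaduto, C.: *Chern–Simons functional, singular instantons, and the four-dimensional clasp number.* arXiv:2007.13160.

[Don] Donaldson, S.K.: *Floer homology groups in Yang–Mills theory.* Cambridge University Press 2002.

[FS] Fintushel, R., and Stern, R.: *The blowup formula for Donaldson invariants.* Ann. of Math. **143**, 529–546 (1996). Numbering as in alg-geom/9405002.

[Kor] Korpas, G.: *Donaldson–Witten theory, surface operators and mock modular forms.* arXiv:1810.07057.

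[Kr] Kronheimer, P.B.: *An obstruction to removing intersection points in immersed surfaces.* Topology **36**, 931–962 (1997).

[KM1] Kronheimer, P.B., and Mrowka, T.S.: *Gauge theory for embedded surfaces I, II.* Topology **32**, 773–826 (1993), and **34**, 37–97 (1995).

[KM2] Kronheimer, P.B., and Mrowka, T.S.: *Embedded surfaces and the structure of Donaldson's polynomial invariants.* J. Diff. Geom. **41**, 573–734 (1995).

[KM3] Kronheimer, P.B., and Mrowka, T.S.: *Knot homology groups from instantons.* J. Topol. **4**, 835–918 (2011).

[KM4] Kronheimer, P.B., and Mrowka, T.S.: *Gauge theory and Rasmussen's invariant.* J. Topol. **6**, 659–674 (2013).

[KM5] Kronheimer, P.B., and Mrowka, T.S.: *Relations in singular instanton homology.* arXiv:2210.07059.

[Mu] Muñoz, V.: *Ring structure of the Floer cohomology of $\Sigma\times S^1$.* Topology **38**, 517–528 (1999).

[OS] Ozsváth, P., and Szabó, Z.: *The symplectic Thom conjecture.* Ann. of Math. **151**, 93–124 (2000).

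[Tan] Tan, M.-C.: *Integration over the u-plane in Donaldson theory with surface operators.* arXiv:0912.4261.
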